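\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{remar}[prop]{Remark}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ad}{\mathbb A}
\newcommand{\mir}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\oS}{\mathfrak o_S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\ba}{\mathbf a}
\newcommand{\Eins}{\mathbf 1}
\def\labelenumi{{\rm(\roman{enumi})}}

\title{On the converse theorem for $\GL_n$ and non-normal cubic base change}
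\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be an irreducible admissible representation of $\GL_n$ over the ad\`eles of a global field, with automorphic central character and convergent $L$-function. We show that $\Pi$ is cuspidal automorphic if the $L$-functions of pairs $L(s,\Pi\times\tau)$ have the expected analytic properties for all cuspidal $\tau$ of degree at most $n/2$. We also prove the variant in which $\tau$ is unramified at a given finite set of places. This is the conjecture of Jacquet, Cogdell and Piatetski-Shapiro; the bound previously known was $n-2$. As an application we establish base change and automorphic induction, for $\GL_n$ with $n$ arbitrary, along any cubic extension of number fields, normal or not. New cases of the strong Artin conjecture follow.
\end{abstract}

\tableofcontents

\section*{Introduction}
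\addcontentsline{toc}{section}{Introduction}
\def\theprop{\Alph{prop}}

Let $k$ be a global field with ring of ad\`eles $\Ad$, let $V=k^n$ with $n\ge2$, and let $G=\GL(V)$. Our subject is the extent to which the $L$- and $\varepsilon$-factors of pairs~\cite{jpss} decide whether a representation of $G(\Ad)$ is automorphic.

The group $G$ has two classes of mirabolic subgroups, attached to hyperplanes and to lines, and a generic representation can be realised on either. Over a non-archimedean local field, Pa\v sk\=unas and Stevens~\cite{ps} made both realisations explicit for the types which induce supercuspidal representations. By passing from one to the other they computed certain $\varepsilon$-factors of pairs. Their Whittaker functions were then applied, in~\cite{jns,alsx}, to Jacquet's local conjecture that a generic representation of $\GL_n$ is determined by its $\gamma$-factors against $\GL_m$ for $m\le n/2$. That conjecture was proved by Chai~\cite{chai} and by Jacquet and Liu~\cite{jliu}; for recent work in this direction see~\cite{ahl,ls}. It is a uniqueness statement, about two representations which are both given. Its global counterpart asserts the existence of an automorphic form, and it is this that we prove.

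Let $\Pi=\bigotimes_v\Pi_v$ be an irreducible admissible representation of $G(\Ad)$. We always assume that its central character is trivial on $k^\times$, and that the Euler product $L(s,\Pi)$ converges absolutely in some right half-plane. For a finite set $S$ of finite places, let $\TT^S(m)$ be the set of cuspidal automorphic representations of the groups $\GL_d(\Ad)$, $1\le d\le m$, which are unramified at every place of $S$. As in~\cite{cps1}, the complete $L$-function $L(s,\Pi\times\tau)$ is called \emph{nice} if it and $L(s,\check\Pi\times\check\tau)$ extend to entire functions, bounded in vertical strips, such that
$$
L(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)\,L(1-s,\check\Pi\times\check\tau).
$$
Our main result, proved in \S\S\ref{special}--\ref{general}, is the following.

\begin{thm}\label{A}
Suppose that $L(s,\Pi\times\tau)$ is nice for every $\tau\in\TT^S(\lfloor n/2\rfloor)$.
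\begin{enumerate}
\item If $S$ is empty, then $\Pi$ is a cuspidal automorphic representation.
\item In general, there is an automorphic representation $\Pi'$ of $G(\Ad)$ such that $\Pi'_v\cong\Pi_v$ for all $v\notin S$.
\end{enumerate}
\end{thm}

This was conjectured by Cogdell and Piatetski-Shapiro~\cite{cps2,cps3}, following Jacquet. The cases $n=2$ and $n=3$ go back to~\cite{jl} and~\cite{jpss79}. For general $n$, the theorem was proved with $n-1$ in place of $\lfloor n/2\rfloor$ in~\cite{cps1}, and with $n-2$ in~\cite{cps2}. Later refinements, such as~\cite{bk}, weaken the hypotheses in other ways. To our knowledge the bound $n-2$ had not been lowered, so that Theorem~\ref{A} is new for every $n\ge5$. In~(i) the bound is optimal (Remark~\ref{sharp}).

\smallskip

We describe the proof before turning to the application. Summing a Whittaker function over the rational points of a mirabolic subgroup gives a function $\Phi_H$ on $G(\Ad)$ for each hyperplane $H$ of $V$, and a function $\Phi_\ell$ for each line $\ell$. One has to show that $\Phi_H$ does not depend on $H$. The functional equations say that certain Fourier coefficients of $\Phi_H-\Phi_\ell$ vanish. In~\cite{cps1,cps2} one pair $(\ell,H)$ is fixed and the equality $\Phi_H=\Phi_\ell$ is proved. For $\ell\subset H$, the generic Fourier coefficient of the difference is governed by $\GL_{n-2}$, which accounts for the bound obtained there.

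We compare two hyperplanes instead. We expand $\Phi_H-\Phi_{H'}$ in a Fourier series and \emph{choose the line separately for each term}. Informally, think of a term as an endomorphism $f$ of $V$, and write $H=\Ker h$ and $\ell=kv$. The twists of degree at most $r$ show that $\Phi_H$ and $\Phi_\ell$ agree at those $f$ for which
$$
h(f^iv)=0,\qquad 0\le i\le n-2-r .
$$
Two hyperplanes impose $2(n-1-r)$ linear conditions on $v$, and there is a non-zero solution as soon as $2r\ge n-1$. The chains of \S\ref{chains} turn this count into a proof.

The analytic input, Proposition~\ref{inversion}, is due to Cogdell and Piatetski-Shapiro, as is the device of passing to a congruence subgroup in~(ii). That the small twists control the large ones is the lesson of the local proofs in~\cite{chai,jliu}, but we use neither these proofs nor the local theorem. Types are not needed either. In~(ii) we start, as in~\cite{ps}, from a Whittaker function whose restriction to the mirabolic subgroup is completely known.

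\medskip

With the bound $n/2$, the converse theorem can be applied repeatedly to its own output. In \S\ref{basechange} we obtain in this way a new case of functoriality.

\begin{thm}\label{B}
Let $K/k$ be a cubic extension of number fields, not necessarily normal, and let $n\ge1$.
\begin{enumerate}
\item Every unitary cuspidal representation of $\GL_n(\Ad_k)$ has a base change to $\GL_n(\Ad_K)$.
\item Every unitary cuspidal representation of $\GL_n(\Ad_K)$ has an automorphic induction to $\GL_{3n}(\Ad_k)$.
\end{enumerate}
Both transfers are isobaric sums of unitary cuspidal representations, and are compatible with the local Langlands correspondence at every place.
\end{thm}

For cyclic extensions, base change and automorphic induction are due to Arthur and Clozel~\cite{ac}. For non-normal cubic extensions, Jacquet, Piatetski-Shapiro and Shalika~\cite{jpss79,jpss81} obtained (ii) for $n=1$ from the converse theorem, and deduced (i) for $n\le3$. Our proof continues their alternation between the two transfers. With the bound $n-2$ it halts at $\GL_6$; with the bound $n/2$ it never halts.

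\begin{cor}\label{C}
Let $k$ be a number field, and let $\rho$ be an irreducible complex representation of $\Gal(\bar k/k)$ whose image is supersolvable of order $2^a3^b$. Then $\rho$ corresponds, at every place, to a cuspidal automorphic representation. Moreover, $\pi\boxtimes\rho$ is automorphic for every unitary cuspidal representation $\pi$ of any $\GL_n(\Ad_k)$.
\end{cor}

The corresponding statement for nilpotent images is in~\cite{ac}.

\medskip

The paper is arranged as follows. In \S\ref{notation} we fix notation and recall what the functional equations say about $\Phi_H-\Phi_\ell$. In \S\ref{chains} we introduce chains and compare their Fourier coefficients. Theorem~\ref{A}(i) is proved in \S\ref{special}. In \S\ref{general} we construct a vector at the places of $S$ for which the same argument applies, and deduce Theorem~\ref{A}(ii). Theorem~\ref{B} and Corollary~\ref{C} are proved in \S\ref{basechange}, which uses only Theorem~\ref{A}(i).

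\section{Notation and Preliminaries}\label{notation}
\def\theprop{\arabic{section}.\arabic{prop}}

For $n=2$, Theorem~\ref{A} is contained in~\cite{jl,cps1}. Until the end of \S\ref{general} we therefore take $n\ge3$, and we put
$$
r=\lfloor n/2\rfloor,\qquad t=n-2-r .
$$
Then $t\ge0$ and
\begin{equation}\label{count}
2(t+1)\le n-1 .
\end{equation}

Fix a non-trivial character $\psi$ of $k\backslash\Ad$. Let $e_1,\dots,e_n$ be the standard basis of $V$, let $V_i$ be the span of $e_1,\dots,e_i$, and let $\Eins_{ij}$ be the matrix units. Subspaces and linear maps are always defined over $k$. For a subspace $X$ of $V$ put
$$
\mir_X=\{g\in G:(g-1)V\subseteq X\},\qquad
N_X=\{g\in\mir_X:(g-1)X=0\}.
$$
The two standard mirabolic subgroups are $\mir=\mir_{V_{n-1}}$ and $\GG=\{g\in G:ge_1=e_1\}$. We write $U$ and $U^-$ for the upper and lower unitriangular groups, and embed $\GL_m$ in the top left corner of $G$. Finally, $k_S=\prod_{v\in S}k_v$, $\oS=\prod_{v\in S}\mathfrak o_v$ and $\Ad=k_S\times\Ad^S$.

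\subsection{Unipotent subgroups and characters}

An \emph{algebra group} is a subgroup $N=1+\mathfrak n$ of $G$, where $\mathfrak n$ is a nilpotent subalgebra (without unit) of $\End_k(V)$. A \emph{linear character} of $N$ is a homomorphism $\chi:N\to\mathbb G_a$ such that $x\mapsto\chi(1+x)$ is linear. An intersection of algebra groups is an algebra group. The quotient $[N]=N(k)\backslash N(\Ad)$ is compact, and we give it volume one.

If $\phi$ is a continuous function on $G(\Ad)$, left invariant under $N(k)$, we put
$$
\phi^{N,\chi}(g)=\int_{[N]}\phi(ug)\,\psi(-\chi(u))\,du .
$$
Then $\phi^{N,\chi}(ug)=\psi(\chi(u))\phi^{N,\chi}(g)$ for $u\in N(\Ad)$. For $\chi=0$ this is the constant term of $\phi$ along $N$.

For $0\le m\le n-2$, let $Y_m$ be the unipotent radical of the stabiliser of the flag $V_{m+1}\subset\dots\subset V_{n-1}$, with the linear character
$$
\chi_m(u)=\sum_{i=m+1}^{n-1}u_{i,i+1}.
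$$
In particular $Y_0=U$, and Whittaker functions are taken with respect to $\psi\circ\chi_0$.

\subsection{Whittaker series}\label{series}

We follow~\cite{cps1}. Let $\Xi_v$ be the induced representation of Langlands type whose unique irreducible quotient is $\Pi_v$; at archimedean places we take the smooth Fr\'echet version. It has a non-zero Whittaker functional, unique up to a scalar, and the same local factors as $\Pi_v$. Put $\Xi=\bigotimes_v\Xi_v$, and let $W_\xi$ be the Whittaker function of $\xi\in\Xi$. The series
$$
\Phi_\xi(g)=\sum_{\gamma\in U(k)\backslash\mir(k)}W_\xi(\gamma g),\qquad
\Phi'_\xi(g)=\sum_{\gamma\in U(k)\backslash\GG(k)}W_\xi(\gamma g)
$$
converge absolutely and locally uniformly to smooth functions of moderate growth~\cite{jpss79,cps1}. We have $\Phi_{g\xi}(x)=\Phi_\xi(xg)$, and similarly for $\Phi'$. We usually drop $\xi$ from the notation.

Since $k^\times$ acts trivially on $\Xi$, the function $\Phi$ is left invariant under the stabiliser of $V_{n-1}$ in $G(k)$, and $\Phi'$ under that of $V_1$. For a hyperplane $H=\gamma V_{n-1}$ and a line $\ell=\gamma'V_1$, with $\gamma,\gamma'\in G(k)$, we may therefore define
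$$
\Phi_H(g)=\Phi(\gamma^{-1}g),\qquad \Phi_\ell(g)=\Phi'(\gamma'^{-1}g),\qquad D_{\ell,H}=\Phi_H-\Phi_\ell .
$$
For all $\gamma\in G(k)$ we have $\Phi_{\gamma H}(\gamma g)=\Phi_H(g)$ and $\Phi_{\gamma\ell}(\gamma g)=\Phi_\ell(g)$.

\begin{lem}\label{cusp}
\begin{enumerate}
\item We have $\Phi^{U,\chi_0}=(\Phi')^{U,\chi_0}=W_\xi$.
\item If $0\ne X\subseteq H$, the constant term of $\Phi_H$ along $N_X$ is zero. If $\ell\subseteq X\ne V$, the constant term of $\Phi_\ell$ along $N_X$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be the antidiagonal permutation matrix. The automorphism $g\mapsto w\,{}^{\top}\!g^{-1}w$ preserves $U$ and exchanges $\mir$ and $\GG$, so it is enough to treat $\Phi$. Choose the coset representatives $\gamma$ in $\GL_{n-1}(k)$. The term $W_\xi(\gamma g)$ transforms under $N_{V_{n-1}}(\Ad)$ by the character defined by the last row of $\gamma$. The terms with last row $(0,\dots,0,1)$ form the analogous series for $\GL_{n-1}$, and (i) follows by induction on $n$.

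For (ii) we may take $H=V_{n-1}$ and $X=V_i$. Integration over $[N_X\cap N_{V_{n-1}}]$ leaves only those $\gamma$ whose last row begins with $i$ zeros. If $i=n-1$ there are none. Otherwise the remaining terms form a sum of left translates of the series for $\GL_{n-1}$, by rational elements of the block $\GL_{n-1-i}$. These elements normalise $N_X\cap\GL_{n-1}$, and induction applies again.
\end{proof}

\subsection{The functional equations}

The next result is the first step in all the converse theorems of Cogdell and Piatetski-Shapiro: see~\cite{cps1,cps2}, and~\cite[\S5.2]{cogdell} for arbitrary $m$. In their notation its conclusion is $\mathbb P_mU_\xi(1)=\mathbb P_mV_\xi(1)$. We recall the argument in order to show where $S$ enters. The convergence assertions are those of the works just cited.

\begin{prop}\label{inversion}
Let $0\le m\le n-2$, and suppose that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\TT^S(m)$. Put $H=V_{n-1}$ and $\ell=ke_{m+1}$. If $\xi$ is fixed by $\GL_m(\oS)$, then
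$$
D_{\ell,H}^{Y_m,\chi_m}(1)=0 .
$$
\end{prop}

\begin{proof}
For $m=0$ this is Lemma~\ref{cusp}(i). For $m\ge1$, let $F_1$ and $F_2$ be the restrictions to $\GL_m(\Ad)$ of $\Phi_H^{Y_m,\chi_m}$ and $\Phi_\ell^{Y_m,\chi_m}$. They are left invariant under $\GL_m(k)$, right invariant under $\GL_m(\oS)$, and rapidly decreasing on each level set of $|\det|$.

Let $\varphi$ be a cusp form on $\GL_m(\Ad)$, or an Eisenstein series induced from cuspidal data with parameter in general position in the domain of convergence, and suppose that $\varphi$ is fixed by $\GL_m(\oS)$. We may take $\xi$ and $\varphi$ to be factorisable. Then $\varphi$ lies in an irreducible generic representation $\tau$ induced from members of $\TT^S(m)$, so that $L(s,\Pi\times\tau)$ is nice. The integral
$$
I_i(s)=\int_{\GL_m(k)\backslash\GL_m(\Ad)}F_i(h)\varphi(h)|\det h|^{s-(n-m)/2}\,dh
$$
converges for $\mathrm{Re}(s)\gg0$ when $i=1$, and for $\mathrm{Re}(s)\ll0$ when $i=2$. The two integrals unfold to the Euler products of the two zeta integrals in the local functional equation~\cite{jpss,jacquet}. Hence
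$$
I_1(s)=e(s)L(s,\Pi\times\tau),\qquad
I_2(s)=e(s)\varepsilon(s,\Pi\times\tau)L(1-s,\check\Pi\times\check\tau),
$$
where $e$ is entire and of finite order in vertical strips. So $I_1$ and $I_2$ continue to the same entire function, which is bounded in vertical strips by the Phragm\'en--Lindel\"of principle. By Mellin inversion, $F_1-F_2$ is orthogonal to $\varphi$ on each level set of $|\det|$. It is therefore orthogonal to all pseudo-Eisenstein series fixed by $\GL_m(\oS)$, and so it vanishes.
\end{proof}

\section{A note on Fourier coefficients}\label{chains}

This section does not involve $\Pi$. Its aim is Proposition~\ref{transfer}, which passes from a Fourier expansion starting at a subspace $X$ to one starting at a hyperplane containing $X$.

\subsection{Chains}

\begin{defi}
Let $X$ be a subspace of $V$. A \emph{chain of length $j\ge0$ from $X$} is a sequence $\bA=(A_1,\dots,A_j)$ of linear maps
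$$
A_i:X_i\longrightarrow X_{i-1}/X_i,
$$
where $X_0=V$, $X_1=X$ and $X_{i+1}=\Ker A_i$.
\end{defi}

The maps are allowed to be zero. Since $A_i$ embeds $X_i/X_{i+1}$ in $X_{i-1}/X_i$, we have
\begin{equation}\label{codim}
\dim V/X_{j+1}\le(j+1)\dim V/X .
\end{equation}
We attach to $\bA$ the algebra group
$$
N_\bA=\{1+x:\ xX_{i-1}\subseteq X_i\ \text{ for }1\le i\le j,\quad xX_j=0\},
$$
and the function
$$
\chi_\bA(1+x)=\sum_{i=1}^j\tr\bigl(A_ix\mid X_{i-1}/X_i\bigr).
$$
This makes sense because $A_ix$ kills $X_i$. It is a linear character, because a product of two such elements $x$ maps $X_{i-1}$ into $\Ker A_i$. The group $N_\bA$ lies in $\mir_X$ and fixes $X_j$ pointwise. For $j=0$ it is trivial. We abbreviate $\phi^{N_\bA,\chi_\bA}$ to $\phi^\bA$.

The group $G(k)$ acts on chains by transport of structure. If $\phi'(\gamma g)=\phi(g)$ for all $g$, then $(\phi')^{\gamma\bA}(\gamma g)=\phi^\bA(g)$.

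For example, the \emph{standard chain} of length $j\le n-1$ from $V_{n-1}$ has $X_i=V_{n-i}$ and $A_ie_{n-i}=e_{n-i+1}$. For $j\ge1$, its group and character are $Y_m$ and $\chi_m$, with $m=n-1-j$.

\begin{lem}\label{expand}
Let $\bA$ be a chain of length $j$ from $X$. Let $\phi$ be a smooth function on $G(\Ad)$, left invariant under those elements of $\mir_X(k)$ which fix $X_{j+1}$ pointwise. Then
$$
\phi^\bA=\sum_{A\in\Hom(X_{j+1},\,X_j/X_{j+1})}\phi^{(\bA,A)},
$$
and the series converges absolutely and locally uniformly.
\end{lem}

\begin{proof}
The group $N'=N_{(\bA,A)}$ does not depend on $A$, and $\phi$ is left invariant under $N'(k)$. Restriction to $X_j$ identifies $N'/N_\bA$ with the vector group $\Hom(X_j/X_{j+1},X_{j+1})$. The character $\chi_{(\bA,0)}$ extends $\chi_\bA$, and $\chi_{(\bA,A)}-\chi_{(\bA,0)}$ runs over all linear forms on $N'/N_\bA$. So the assertion is the Fourier expansion of the smooth function $u\mapsto\phi^\bA(ug)\psi(-\chi_{(\bA,0)}(u))$ on the compact abelian group $[N'/N_\bA]$, evaluated at $u=1$.
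\end{proof}

\subsection{Compatible chains}

Let $H$ be a hyperplane containing $X$. Let $\bA$ be a chain of length $j$ from $X$, and let $\ba=(a_1,\dots,a_l)$ be a chain of length $l\le j$ from $H$, with subspaces $H_0=V$, $H_1=H$, $H_{i+1}=\Ker a_i$. We say that $\ba$ is \emph{compatible} with $\bA$ if $\chi_\ba=\chi_\bA$ on $N_\ba\cap N_\bA$.

\begin{lem}\label{compat}
Suppose that $\ba$ is compatible with $\bA$. Then $X_i\subseteq H_i$ for $0\le i\le l+1$, and
$$
a_iw\equiv A_iw\pmod{H_i},\qquad w\in X_i,\quad 1\le i\le l .
$$
\end{lem}

\begin{proof}
We have $X_0=H_0$ and $X_1\subseteq H_1$. Let $1\le i\le l$, and suppose that $X_i\subseteq H_i$. Take $w\in X_i$ and a linear form $\varphi$ on $V$ which vanishes on $H_i$, and define $x$ by $x(y)=\varphi(y)w$. Then $xV\subseteq X_i\subseteq H_i$ and $xH_i=xX_i=0$, so $1+x$ lies in $N_\ba\cap N_\bA$.

In the sum defining $\chi_\bA(1+x)$, a term of index $i'<i$ vanishes because $A_{i'}w=0$. A term of index $i'>i$ vanishes because $xX_{i'-1}=0$. So $\chi_\bA(1+x)=\varphi(A_iw)$, and in the same way $\chi_\ba(1+x)=\varphi(a_iw)$. As $\varphi$ is arbitrary, the congruence follows. It implies that $X_{i+1}\subseteq H_{i+1}$, and we conclude by induction.
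\end{proof}

\begin{prop}\label{transfer}
Let $\ell\subseteq X\subseteq H$, where $\ell$ is a line and $H$ a hyperplane. Let $D$ be a smooth function on $G(\Ad)$, left invariant under those elements of $\mir_H(k)$ which fix $\ell$ pointwise. Let $\bA$ be a chain of length $j$ from $X$, with $\ell\subseteq X_j$.

If $D^\bA(g)\ne0$, then there are a chain $\ba$ of length $j$ from $H$, compatible with $\bA$, and an element $u\in N_\bA(\Ad)$, such that $D^\ba(ug)\ne0$. We may take the $S$-component of $u$ to lie in $\GL_n(\oS)$.
\end{prop}

\begin{proof}
Put $N=N_\bA$ and $\chi=\chi_\bA$. The group $N$ lies in $\mir_H$ and fixes $\ell$ pointwise. Hence $N(k)$ permutes the chains from $H$, and $D$ is left invariant under $N(k)$.

Let $\ba$ be a chain of length $l\le j$ from $H$, with $\ell\subseteq H_l$. Then $D^\ba$ is defined, and
\begin{equation}\label{equiv}
D^{\gamma\ba}(\gamma x)=D^\ba(x),\qquad \gamma\in N(k),\quad x\in G(\Ad).
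\end{equation}
Let $Z_\ba$ be the stabiliser of $\ba$ in $N$. It is an algebra group, since it is defined by the conditions of preserving the $H_i$ and commuting with the $a_i$. It normalises $N_\ba$, preserves $\chi_\ba$, and contains $N\cap N_\ba$. By~\eqref{equiv} we may define
$$
F_\ba=(D^\ba)^{Z_\ba,\chi}.
$$
Call $\ba$ \emph{active} if $F_\ba$ is not identically zero on $N(\Ad)g$. The empty chain is active, by hypothesis.

\textit{Step 1. An active chain is compatible with $\bA$.} Let $z$ be an adelic point of $N\cap N_\ba$. Since $z\in Z_\ba(\Ad)$, we have $F_\ba(zx)=\psi(\chi(z))F_\ba(x)$. On the other hand, for $u\in Z_\ba(\Ad)$,
$$
D^\ba(uzx)=D^\ba\bigl((uzu^{-1})ux\bigr)=\psi(\chi_\ba(z))D^\ba(ux),
$$
so that $F_\ba(zx)=\psi(\chi_\ba(z))F_\ba(x)$. As $F_\ba\ne0$, the character $\psi\circ(\chi-\chi_\ba)$ is trivial on the adelic points of $N\cap N_\ba$. So the linear form $\chi-\chi_\ba$ vanishes on this group.

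\textit{Step 2. An active chain of length $l<j$ has an active extension of length $l+1$.} By Step~1 and Lemma~\ref{compat} we have $\ell\subseteq X_{l+1}\subseteq H_{l+1}$. So Lemma~\ref{expand} gives $D^\ba=\sum D^{\ba'}$, where $\ba'$ runs over the extensions of $\ba$ of length $l+1$. The group $Z_\ba(k)$ permutes these extensions, and the stabiliser of $\ba'$ is $Z_{\ba'}(k)$. The series converges absolutely and uniformly on compact sets, so we may collect the terms into orbits and unfold. By~\eqref{equiv} this gives
$$
F_\ba(x)=\sum_{\ba'}\int_{Z_{\ba'}(\Ad)\backslash Z_\ba(\Ad)}F_{\ba'}(ux)\,\psi(-\chi(u))\,du ,
$$
where $\ba'$ now runs over representatives of the orbits. Hence some $\ba'$ is active.

\textit{Step 3.} We obtain an active chain $\ba$ of length $j$. It is compatible with $\bA$, and $D^\ba(ug)\ne0$ for some $u\in N(\Ad)$. By weak approximation, $u=\gamma u'$ with $\gamma\in N(k)$ and with $u'$ having its $S$-component in $\GL_n(\oS)$. Then $D^{\gamma^{-1}\ba}(u'g)\ne0$, by~\eqref{equiv}. The chain $\gamma^{-1}\ba$ is again compatible with $\bA$, since $\gamma$ normalises $N$ and preserves $\chi$.
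\end{proof}

The invariance hypothesis of Proposition~\ref{transfer} is satisfied by $D=D_{\ell,H}$.

\section{The proof of Theorem~\ref{A} when $S$ is empty}\label{special}

In this section $S$ is empty and the hypothesis of Theorem~\ref{A} is in force. Applying Proposition~\ref{inversion} to all translates of $\xi$, we see that
\begin{equation}\label{hyp}
D_{ke_{m+1},V_{n-1}}^{Y_m,\chi_m}=0\quad\text{on }G(\Ad),\qquad 0\le m\le r .
\end{equation}
We first restate this without reference to a basis.

\begin{prop}\label{vanish}
Let $\ba$ be a chain of length $t$ from a hyperplane $H$, and let $\ell$ be a line in $H_{t+1}$. Then $D_{\ell,H}^\ba=0$.
\end{prop}

\begin{proof}
Put $D=D_{\ell,H}$. Consider first any chain $\mathbf b=(b_1,\dots,b_l)$ from $H$, with $\ell\subseteq H_l$. If some $b_i$ is zero, then $\chi_{\mathbf b}$ is trivial on the normal subgroup $N_{H_i}$ of $N_{\mathbf b}$. Since $\ell\subseteq H_i\subseteq H$, Lemma~\ref{cusp}(ii) gives $D^{\mathbf b}=0$. So if $D^{\mathbf b}\ne0$, then $\dim H_i=n-i$ for all $i\le l+1$.

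Now suppose that $D^\ba\ne0$. By Lemma~\ref{expand}, a chain $\mathbf b$ of length $l$ with $D^{\mathbf b}\ne0$ can be extended to another such chain, provided that $\ell\subseteq H_{l+1}$. The dimensions drop at each step. So we arrive at an extension $\mathbf b$ of $\ba$, of length $l\ge t+1$, such that
$$
D^{\mathbf b}\ne0,\qquad \ell\subseteq H_l,\qquad \ell\not\subseteq H_{l+1}.
$$
Let $v_l$ span $\ell$, and choose in turn $v_{i-1}\in H_{i-1}$ representing $b_iv_i$. Then $H_i=kv_i\oplus H_{i+1}$ for $0\le i\le l$. Put $m=n-1-l=\dim H_{l+1}$. There is a $\gamma\in G(k)$ with $\gamma e_{n-i}=v_i$ for $0\le i\le l$ and $\gamma V_m=H_{l+1}$. It carries $ke_{m+1}$, $V_{n-1}$ and the standard chain of length $l$ to $\ell$, $H$ and $\mathbf b$. Since $m\le n-2-t=r$, equation~\eqref{hyp} gives $D^{\mathbf b}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(i)]
Let $H$ and $H'$ be distinct hyperplanes, and put
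$$
X=H\cap H',\qquad \Delta=\Phi_H-\Phi_{H'} .
$$
The function $\Delta$ is left invariant under $\mir_X(k)$. By repeated use of Lemma~\ref{expand}, it is zero if $\Delta^\bA=0$ for every chain $\bA$ of length $t$ from $X$.

Let $\bA$ be such a chain. By~\eqref{codim} and~\eqref{count}, the space $X_{t+1}$ has codimension at most $2(t+1)\le n-1$. We can therefore choose a line $\ell\subseteq X_{t+1}$, and then
$$
\Delta^\bA=D_{\ell,H}^\bA-D_{\ell,H'}^\bA .
$$
Suppose that $D_{\ell,H}^\bA\ne0$. Proposition~\ref{transfer} gives a chain $\ba$ of length $t$ from $H$, compatible with $\bA$, such that $D_{\ell,H}^\ba\ne0$. By Lemma~\ref{compat} we have $\ell\subseteq X_{t+1}\subseteq H_{t+1}$, and this contradicts Proposition~\ref{vanish}. So $D_{\ell,H}^\bA=0$, and likewise $D_{\ell,H'}^\bA=0$. Hence $\Delta=0$.

Thus $\Phi_H$ does not depend on $H$, which means that $\Phi_\xi$ is left invariant under $G(k)$. By Lemma~\ref{cusp}, the map $\xi\mapsto\Phi_\xi$ is a non-zero intertwining map from $\Xi$ to the space of cusp forms with the central character of $\Pi$. This space is semisimple (on finite vectors), and $\Pi$ is the only irreducible quotient of $\Xi$. So $\Pi$ is cuspidal automorphic.
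\end{proof}

\begin{remar}\label{sharp}\rm
For $n\ge4$ and $p>n$, Adrian~\cite{adrian} constructs two inequivalent supercuspidal representations of $\GL_n$ over a $p$-adic field which have the same $\gamma$-factors against all representations of degree less than $r$. Their central characters then agree. Realise the first as a local component of a cuspidal automorphic representation~\cite[Appendice~1]{henniart84}, and replace this component by the second. The $L$-functions twisted by $\TT^\emptyset(r-1)$ remain nice, but by strong multiplicity one the new representation is not cuspidal automorphic. So $\lfloor n/2\rfloor$ cannot be lowered in Theorem~\ref{A}(i).
\end{remar}

\section{The proof of Theorem~\ref{A} in the general case}\label{general}

Now let $S$ be non-empty, and assume the hypothesis of Theorem~\ref{A}. We can apply Proposition~\ref{inversion} only to vectors fixed by $\GL_m(\oS)$, and so the argument of \S\ref{special} applies only to certain integral chains. We will construct a vector at $S$ to which no other chains contribute.

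The global $\varepsilon$-factors do not depend on $\psi$, so we may assume that $\psi$ has conductor $\mathfrak o_v$ at each $v\in S$. Let $R=k\cap\oS$, a semi-local principal ideal domain, and let $\varpi\in R$ be a uniformiser at every place of $S$. For $M\ge1$ put $\KK_M=1+\varpi^M\mathbb M_n(\oS)$.

Write $\Xi=\Xi_S\otimes\Xi^S$. The restrictions to $\mir(k_S)$ of the Whittaker functions of $\Xi_S$ include all smooth Whittaker functions on $\mir(k_S)$ with compact support modulo $U(k_S)$~\cite[\S3]{bz}. Averaging over $\mir(\oS)$, we obtain a vector $\xi^\circ\in\Xi_S$ such that
\begin{equation}\label{xizero}
\begin{gathered}
\xi^\circ\text{ is fixed by }\mir(\oS),\qquad W_{\xi^\circ}(1)=1,\\
W_{\xi^\circ}|_{\mir(k_S)}\text{ is supported on }U(k_S)\mir(\oS).
\end{gathered}
\end{equation}

Let $\phi=\phi_\xi$ be one of the functions $\Phi_H$, $\Phi_\ell$, or a difference or Fourier coefficient of these. We say that $\phi$ \emph{vanishes at} $\eta\in\Xi_S$ if $\phi_{\eta\otimes\zeta}(1)=0$ for all $\zeta\in\Xi^S$. For $\gamma\in G(k)$, the function $g\mapsto\phi(\gamma^{-1}g)$ vanishes at $\eta$ if and only if $\phi$ vanishes at $\gamma^{-1}\eta$. From now on $H=V_{n-1}$.

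\subsection{Integral chains}

\begin{lem}\label{integral}
Let $\bA$ be a chain of length $t+1$ from a subspace $X$ of $H$. Suppose that there are vectors $v_i\in X_i\cap R^n$, $0\le i\le t+1$, such that $v_{i-1}$ represents $A_iv_i$ for $i\ge1$, and the last coordinate of $v_0$ is a unit of $R$. Put $\ell=kv_{t+1}$. Then $D_{\ell,H}^\bA$ vanishes at $\xi^\circ$.
\end{lem}

\begin{proof}
After scaling, the last coordinate of $v_0$ is $1$. In particular $v_0\notin X_1$, and hence $v_i\notin X_{i+1}$ for all $i$; so $\ell$ is a line. Put $D=D_{\ell,H}$, and suppose that $D^\bA$ does not vanish at $\xi^\circ$. We have $N_\bA\subseteq\mir$, so Proposition~\ref{transfer} and~\eqref{xizero} give a chain $\ba$ of length $t+1$ from $H$, compatible with $\bA$, such that $D^\ba$ does not vanish at $\xi^\circ$. By Lemma~\ref{compat}, $v_i\in H_i$ and $v_{i-1}$ represents $a_iv_i$.

We claim that
\begin{equation}\label{split}
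H_i\cap R^n=Rv_i\oplus(H_{i+1}\cap R^n),\qquad 0\le i\le t+1 .
\end{equation}
This is clear for $i=0$. If it holds for all indices less than $i$, there is a linear form $\varphi:R^n\to R$ which vanishes on $H_i$ and has $\varphi(v_{i-1})=1$. Take $w\in H_i\cap R^n$ and $c\in\oS$. The map $z:y\mapsto y+c\,\varphi(y)w$ lies in $N_\ba(k_S)\cap\mir(\oS)$, so it fixes $\xi^\circ$. As $D^\ba$ does not vanish at $\xi^\circ$, we must have $\psi(\chi_\ba(z))=1$. But $\chi_\ba(z)=c\,\varphi(a_iw)$, and $c$ is arbitrary, so $\varphi(a_iw)\in R$. Therefore $w-\varphi(a_iw)v_i$ lies in $H_{i+1}\cap R^n$, and~\eqref{split} follows.

By~\eqref{split}, there is a $\delta\in\GL_n(R)$ with $\delta e_{n-i}=v_i$ for $0\le i\le t+1$, and $\delta V_r=H_{t+2}$. Its last row is $(0,\dots,0,1)$, so it lies in $\mir(\oS)$ and fixes $\xi^\circ$. It carries $ke_{r+1}$ and the standard chain of length $t+1$ to $\ell$ and $\ba$. Since $\xi^\circ$ is fixed by $\GL_r(\oS)$, Proposition~\ref{inversion} with $m=r$ shows that $D^\ba$ vanishes at $\xi^\circ$. This is a contradiction.
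\end{proof}

\subsection{A particular vector}

For $0\le i\le t+1$, let $X_i$ be the span of $e_{i+1},\dots,e_{n-i}$, which is non-zero by~\eqref{count}, and put $X=X_1$. For $1\le i\le t+1$, identify $X_{i-1}/X_i$ with the span of $e_i$ and $e_{n+1-i}$. Define $B_i:X_i\to X_{i-1}/X_i$ by
$$
B_ie_{n-i}=e_{n+1-i}\quad(1\le i\le t+1),\qquad B_ie_{i+1}=e_i\quad(1\le i\le t),
$$
the other basis vectors being sent to zero. For $i\le t$, the map $B_i$ is surjective with kernel $X_{i+1}$. So $\bB=(B_1,\dots,B_{t+1})$ is a chain from $X$; we write $\bB_i=(B_1,\dots,B_i)$. The group $N_\bB$ lies in $\mir$, it is a product of root subgroups, and
$$
\chi_\bB(u)=\sum_{i=1}^{t+1}u_{n-i,n+1-i}+\sum_{i=1}^tu_{i+1,i}.
$$
In particular $\chi_\bB=\chi_0$ on $N_\bB\cap U$.

For $1\le i\le t+1$, let $Q_i\subseteq N_\bB$ be the vector group of all $1+x$, where $x$ maps $e_i$ and $e_{n+1-i}$ into $X_i$ and kills the other basis vectors. Starting from $\eta_{t+2}=\xi^\circ$, we define vectors $\eta_{t+1},\dots,\eta_1$ of $\Xi_S$. Given $\eta_{i+1}$, choose $M_i\ge1$ such that $\KK_{M_i}$ fixes $\eta_{i+1}$. Let $\eta_i$ be the average of $\psi(-\chi_\bB(z))\,z\eta_{i+1}$ over the compact group of those $z=1+x\in Q_i(k_S)$ for which $x$ has entries in $\varpi^{-M_i}\oS$. Finally, put $\eta=\eta_1$.

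\begin{lem}\label{nonzero}
The function $W_\eta$ is not identically zero on $\mir(k_S)$.
\end{lem}

\begin{proof}
For $\xi$ in the $\mir(k_S)$-module generated by $\xi^\circ$, put
$$
\mu(\xi)=\int_{(N_\bB\cap U)(k_S)\backslash N_\bB(k_S)}W_\xi(u)\,\psi(-\chi_\bB(u))\,du .
$$
This can be written as an integral over $(N_\bB\cap U^-)(k_S)$, where the integrand has compact support. The functional $\mu$ transforms under $N_\bB(k_S)$ by $\psi\circ\chi_\bB$, so $\mu(\eta)=\mu(\xi^\circ)$. An element of $U^-(k_S)$ lies in $U(k_S)\GL_n(\oS)$ only if it is integral. By~\eqref{xizero}, $\mu(\xi^\circ)$ is therefore the volume of $(N_\bB\cap U^-)(\oS)$, which is non-zero.
\end{proof}

Choose $M\ge1$ such that $\KK_M$ fixes both $\xi^\circ$ and $\eta$.

\begin{prop}\label{local}
Let $\gamma=1+\epsilon\Eins_{n1}$, with $\epsilon\in\varpi^MR$. Then $\Delta=\Phi_H-\Phi_{\gamma H}$ vanishes at $\eta$.
\end{prop}

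\begin{proof}
The element $\gamma$ fixes $X$ pointwise. So $X\subseteq H\cap\gamma H$, and $\Delta$ is left invariant under $\mir_X(k)$.

Let $1\le i\le t+1$. On $Q_i$, the character of the chain $(\bB_{i-1},A)$ is $1+x\mapsto\tr(Ax)$, while $\chi_\bB$ is $1+x\mapsto\tr(B_ix)$. So Lemma~\ref{expand} and the orthogonality of characters give
\begin{equation}\label{cut}
\Delta^{\bB_{i-1}}_{\eta_i\otimes\zeta}(1)=\sum_{A\equiv B_i}\Delta^{(\bB_{i-1},A)}_{\eta_{i+1}\otimes\zeta}(1),\qquad \zeta\in\Xi^S,
\end{equation}
where $A\equiv B_i$ means that $A-B_i$ has entries in $\varpi^{M_i}R$. We show, by descending induction on $i$, that $\Delta^{\bB_{i-1}}$ vanishes at $\eta_i$. The case $i=1$ is the Proposition.

Suppose first that $i=t+1$. Let $A\equiv B_{t+1}$, and write $(\bB_t,A)=\bA=(A_1,\dots,A_{t+1})$. Put $v_{t+1}=e_{n-t-1}$ and, successively, $v_{j-1}=A_jv_j$, viewed in the span of $e_j$ and $e_{n+1-j}$. Then $v_j\in X_j\cap R^n$ and $v_j\equiv e_{n-j}$ modulo $\varpi$. Put $\ell=kv_{t+1}$. Lemma~\ref{integral} shows that $D_{\ell,H}^\bA$ vanishes at $\xi^\circ$. The lemma also applies to the chain $\gamma^{-1}\bA$ and the vectors $\gamma^{-1}v_j$. Since $\gamma$ fixes $\ell$ and $\xi^\circ$, it shows that $D_{\ell,\gamma H}^\bA$ vanishes at $\xi^\circ$. So $\Delta^\bA=D_{\ell,H}^\bA-D_{\ell,\gamma H}^\bA$ vanishes at $\xi^\circ=\eta_{t+2}$, and every term of~\eqref{cut} is zero.

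Now suppose that $i\le t$, and that $\Delta^{\bB_i}$ vanishes at $\eta_{i+1}$. Let $A\equiv B_i$, and let $\sigma:X_{i-1}/X_i\to X_i$ be an integral section of $B_i$. Define $\delta$ to be $1+\sigma(A-B_i)$ on $X_i$, and the identity on the basis vectors outside $X_i$. Then $\delta\in\mir_X(k)\cap\KK_{M_i}$ and $A=B_i\delta$. As $(\delta-1)V\subseteq X_i$, the element $\delta$ fixes the chain $\bB_{i-1}$, and it carries $(\bB_{i-1},A)$ to $\bB_i$. It also fixes $\Delta$ and $\eta_{i+1}$. So $\Delta^{(\bB_{i-1},A)}$ vanishes at $\eta_{i+1}$, and again every term of~\eqref{cut} is zero.
\end{proof}

\subsection{The automorphic representation}

\begin{proof}[Proof of Theorem~\ref{A}(ii)]
For $\zeta\in\Xi^S$, let $f_\zeta$ be the restriction of $\Phi_{\eta\otimes\zeta}$ to $G(\Ad^S)$. It is left invariant under the stabiliser of $H$ in $G(k)\cap\KK_M$. By Proposition~\ref{local}, it is also left invariant under $1+\epsilon\Eins_{n1}$, for $\epsilon\in\varpi^MR$. For $1<j<n$, the commutator of this element with $1+\epsilon'\Eins_{1j}$ is $1+\epsilon\epsilon'\Eins_{nj}$. So $f_\zeta$ is invariant under $1+\epsilon\Eins_{nj}$ for all $j<n$ and $\epsilon\in\varpi^{2M}R$. Every element of
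$$
\Gamma=G(k)\cap\KK_{2M}
$$
is the product of an element of $\Gamma$ stabilising $H$ and of matrices of this last form. Hence $f_\zeta$ is left invariant under $\Gamma$.

Some $f_\zeta$ is non-zero. Otherwise every $\Phi_{\eta\otimes\zeta}$ would vanish on $\KK_M\times G(\Ad^S)$ and hence, by weak approximation in $\mir$, on $\mir(k_S)\times G(\Ad^S)$. By Lemma~\ref{cusp}(i) so would $W_{\eta\otimes\zeta}$, contrary to Lemma~\ref{nonzero}.

We now conclude as in~\cite{cps1,cps2}. We have $G(\Ad)=G(k)\cdot(\KK_{2M}\times G(\Ad^S))$, so $f_\zeta$ extends uniquely to a function $\tilde f_\zeta$ on $G(k)\backslash G(\Ad)/\KK_{2M}$. This function has a central character. It has moderate growth because $\Phi$ does, a compact subset of $G(k_S)$ being covered by finitely many cosets $\gamma\KK_{2M}$ with $\gamma\in G(k)$. Thus $\zeta\mapsto\tilde f_\zeta$ is a non-zero equivariant map from the finite vectors of $\Xi^S$ to the space of automorphic forms.

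The module $\Xi^S$ is cyclic. Let $\Pi'$ be an irreducible quotient of the $G(\Ad)$-module generated by the image of a generator. Then $\Pi'$ is automorphic, and there is a non-zero equivariant map from $\Xi^S$ to $\Pi'$. So, for $v\notin S$, the representation $\Pi'_v$ is a quotient of $\Xi_v$, and $\Pi'_v\cong\Pi_v$.
\end{proof}

\section{Application to base change}\label{basechange}

In this section $k$ is a number field and $K/k$ is an extension of degree $d\in\{2,3\}$. We prove the assertions of Theorem~\ref{B} for both values of $d$, with $dn$ in place of $3n$. The quadratic case is known~\cite{ac}, but we need it for the cubic case and the same argument gives it.

\subsection{Preparation}

A \emph{family} of degree $n$ over a number field is a collection $x=(x_v)$, in which $x_v$ is the isomorphism class of a Frobenius-semisimple $n$-dimensional representation of the Weil--Deligne group at $v$ (of the Weil group, if $v$ is archimedean), and almost all $x_v$ are unramified. The local Langlands correspondence~\cite{ht,henniart} identifies families of degree $n$ with irreducible admissible representations of $\GL_n$ over the ad\`eles. It respects central characters, duals, twists, and the local factors of pairs. Direct sums, tensor products and duals of families are formed place by place. Direct summands can be cancelled: $x\oplus z=y\oplus z$ implies $x=y$.

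We call a family \emph{cuspidal} if it corresponds to a unitary cuspidal representation, and \emph{automorphic} if it is a finite, possibly empty, direct sum of cuspidal families. These summands are uniquely determined~\cite{js}. For automorphic families $x=\bigoplus x_i$ and $y=\bigoplus y_j$, with the $x_i$ and $y_j$ cuspidal, let $\langle x,y\rangle$ be the number of pairs $(i,j)$ with $x_i=y_j$. We use two standard properties of Rankin--Selberg $L$-functions.
\begin{itemize}
\item[(a)] If no $x_i$ is a twist of a $y_j$ by a character $|\cdot|^{s_0}$ with $\mathrm{Re}(s_0)=0$, then $L(s,x\otimes\check y)$ is nice~\cite{jpss,mw,gs}.
\item[(b)] The partial $L$-function of $x\otimes\check y$ is meromorphic, and its order at $s=1$ is exactly $-\langle x,y\rangle$~\cite{js,shahidi}.
\end{itemize}

For a family $x$ over $k$ and a family $y$ over $K$, define
$$
(\Res x)_w=x_v|_{K_w}\quad(w\mid v),\qquad
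(\Ind y)_v=\bigoplus_{w\mid v}\Ind_{K_w}^{k_v}y_w .
$$
Theorem~\ref{B} says that $\Res$ and $\Ind$ take cuspidal families to automorphic ones. We denote both operations by $T$. Thus $T$ takes a family over either of the two fields to a family over the other. It commutes with direct sums, with duals, and with twisting by $|\cdot|^{s_0}$. If $x$ and $y$ are families over different fields, the inductivity of local factors gives
\begin{equation}\label{adjoint}
L(s,Tx\otimes\check y)=L(s,x\otimes T\check y),\qquad
\varepsilon(s,Tx\otimes\check y)=\varepsilon(s,x\otimes T\check y).
\end{equation}
The second equality holds because the product of the local Langlands constants of $K/k$ is $1$.

If $x$ is cuspidal, the representation attached to $Tx$ satisfies the standing hypotheses of Theorem~\ref{A}. Indeed its Euler product converges in a half-plane, and its central character is the unitary id\`ele class character
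$$
\det\Res x=\det x\circ\mathrm N_{K/k},\qquad\text{or}\qquad
\det\Ind x=(\det x)|_{\Ad_k^\times}\cdot(\det\Ind1)^{\deg x}.
$$

\begin{lem}\label{mackey}
If $K/k$ is not normal, assume Theorem~\ref{B} for all quadratic extensions. Then $TTy$ is automorphic for every cuspidal family $y$, over $k$ or over $K$.
\end{lem}

\begin{proof}
If $K/k$ is cyclic, then $TTy$ is the sum of the twists of $y$ by the characters of $\Gal(K/k)$, or the sum of the Galois conjugates of $y$, according as $y$ is over $k$ or over $K$.

Otherwise let $\tilde K$ be the normal closure of $K/k$, and let $k'$ be its quadratic subfield over $k$. Let $\sigma$ generate $\Gal(\tilde K/k')$, and let $\omega$ be a non-trivial character of this group. We have $\Ind_K^k1=1\oplus\Ind_{k'}^k\omega$ and $K\otimes_kK\cong K\times\tilde K$. So the projection formula and Mackey's formula give, at every place,
$$
TTy=y\oplus\Ind_{k'}^k\bigl(\omega\otimes\Res_{k'}y\bigr),\qquad\text{or}\qquad
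TTy=y\oplus\Ind_{\tilde K}^K\bigl((\Res_{\tilde K}y)^\sigma\bigr),
$$
according as $y$ is over $k$ or over $K$. The extensions $k'/k$ and $\tilde K/K$ are quadratic, so these families are automorphic.
\end{proof}

\subsection{The proof of Theorem~\ref{B}}

We treat all quadratic extensions first and then all cubic ones, so that Lemma~\ref{mackey} is available. Define the \emph{size} of a family by
$$
\|x\|=\deg x\quad\text{over }k,\qquad \|x\|=\sqrt d\,\deg x\quad\text{over }K .
$$
Size is additive, and in both directions
$$
\|Tx\|=\sqrt d\,\|x\| .
$$
Only finitely many sizes lie below any given bound. We may therefore show that $Tx$ is automorphic, for $x$ cuspidal, by induction on $\|x\|$.

Let $x$ be cuspidal. If $\deg Tx=1$ then $Tx$ is a Hecke character, so we suppose that $\deg Tx\ge2$. Let $\mathcal Y$ be the set of cuspidal families $y$, over the same field as $Tx$, such that $\deg y\le\frac12\deg Tx$. Since $d<4$, we have
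$$
\|y\|\le\tfrac12\sqrt d\,\|x\|<\|x\|,\qquad y\in\mathcal Y .
$$
So $Ty$ is automorphic for every $y\in\mathcal Y$, by the inductive hypothesis.

\textit{Case 1: $x$ is not a cuspidal summand of $Ty$ for any $y\in\mathcal Y$.} The set $\mathcal Y$ is stable under twisting by $|\cdot|^{s_0}$ with $\mathrm{Re}(s_0)=0$. So~\eqref{adjoint} and~(a) show that $L(s,Tx\otimes\check y)$ is nice for all $y\in\mathcal Y$. Passing to non-unitary twists only shifts $s$. By Theorem~\ref{A}(i), the family $Tx$ is cuspidal.

\textit{Case 2: $Ty=x\oplus x'$, with $y\in\mathcal Y$ and $x'$ automorphic.} We have
$$
\|x'\|=\sqrt d\,\|y\|-\|x\|\le(\tfrac d2-1)\|x\|\le\tfrac12\|x\| .
$$
So $Tx'$ is automorphic, by the inductive hypothesis. By Lemma~\ref{mackey}, so is
\begin{equation}\label{sum}
TTy=Tx\oplus Tx' .
\end{equation}
Let $z$ be a cuspidal summand of $Tx'$. Then $\|z\|\le\sqrt d\,\|x'\|<\|x\|$, so $Tz$ is automorphic too. By~\eqref{sum} and~\eqref{adjoint},
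$$
L(s,TTy\otimes\check z)=L(s,x\otimes T\check z)\,L(s,Tx'\otimes\check z),
$$
and the same holds for partial $L$-functions. Comparing orders at $s=1$ by means of~(b), we obtain
$$
\langle TTy,z\rangle=\langle x,Tz\rangle+\langle Tx',z\rangle\ge\langle Tx',z\rangle .
$$
So each cuspidal summand of $Tx'$ occurs in $TTy$ with at least the same multiplicity. Hence $TTy=u\oplus Tx'$ for some automorphic family $u$. Cancelling $Tx'$ in~\eqref{sum} gives $Tx=u$.

This completes the induction, and with it the proof of Theorem~\ref{B}. \hfill$\square$

\begin{remar}\rm
The induction closes because $\frac12\sqrt d<1$. For $d=4$ this inequality becomes an equality, and the argument gives no information about general quartic extensions.
\end{remar}

\subsection{Artin representations}

By transitivity, restriction and induction preserve automorphic families along any tower of extensions of degree at most $3$. We deduce Corollary~\ref{C} from this.

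\begin{proof}[Proof of Corollary~\ref{C}]
Let $\Gamma$ be the image of $\rho$. Being supersolvable, $\Gamma$ is monomial, so $\rho$ is induced from a character $\chi$ of a subgroup $\Gamma'$. Subgroups of $\Gamma$ are supersolvable, and a maximal subgroup of a supersolvable group has prime index. So $\Gamma'$ is joined to $\Gamma$ by a sequence of subgroups, each of index $2$ or $3$ in the next. The fixed field $k'$ of $\Gamma'$ is therefore reached from $k$ by a tower of quadratic and cubic extensions.

By class field theory, $\chi$ is a Hecke character of $k'$. For any cuspidal family $x$ over $k$, the family
$$
x\otimes\rho=\Ind_{k'}^k\bigl(\chi\otimes\Res_{k'}x\bigr)
$$
is then automorphic. This is the second assertion. Taking $x$ to be the trivial character, we see that $\rho$ is automorphic. As $\rho$ is irreducible, the Artin $L$-function $L(s,\rho\otimes\check\rho)$ has a simple pole at $s=1$. So $\langle\rho,\rho\rangle=1$ by~(b), and $\rho$ is cuspidal.
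\end{proof}

\begin{thebibliography}{99}

\bibitem{adrian} M.~Adrian, \emph{On the sharpness of the bound for the local converse theorem of $p$-adic $\GL_N$, general $N$}, preprint (2023).

\bibitem{ahl} M.~Adrian, M.~Horzepa and D.~C.~Luo, \emph{Local converse theorems for $k$-middle supercuspidal representations of $p$-adic $\GL(kn)$}, arXiv:2610.24918.

\bibitem{alsx} M.~Adrian, B.~Liu, S.~Stevens and P.~Xu, \emph{On the Jacquet conjecture on the local converse problem for $p$-adic $\GL_N$}, Represent. Theory \textbf{20} (2016), 1--13.

\bibitem{ac} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, Princeton, 1989.

\bibitem{bz} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Induced representations of reductive $\mathfrak p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.

\bibitem{bk} A.~R.~Booker and M.~Krishnamurthy, \emph{A converse theorem for $\GL(n)$}, Adv. Math. \textbf{296} (2016), 154--180.

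\bibitem{chai} J.~Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. \textbf{21} (2019), 1703--1728.

\bibitem{cogdell} J.~W.~Cogdell, \emph{$L$-functions and converse theorems for $\GL_n$}, in: Automorphic forms and applications, IAS/Park City Math. Ser. 12, Amer. Math. Soc., 2007, 97--177.

\bibitem{cps1} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES \textbf{79} (1994), 157--214.

\bibitem{cps2} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$, II}, J. Reine Angew. Math. \textbf{507} (1999), 165--188.

\bibitem{cps3} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, \emph{Converse theorems, functoriality, and applications to number theory}, Proc. ICM (Beijing, 2002), Vol.~II, 119--128.

\bibitem{gs} S.~Gelbart and F.~Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. \textbf{14} (2001), 79--107.

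\bibitem{ht} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, Princeton, 2001.

\bibitem{henniart84} G.~Henniart, \emph{La conjecture de Langlands locale pour $\GL(3)$}, M\'em. Soc. Math. France \textbf{11--12} (1984).

\bibitem{henniart} G.~Henniart, \emph{Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique}, Invent. Math. \textbf{139} (2000), 439--455.

\bibitem{jacquet} H.~Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. \textbf{489} (2009), 57--172.

\bibitem{jl} H.~Jacquet and R.~P.~Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{jliu} H.~Jacquet and B.~Liu, \emph{On the local converse theorem for $p$-adic $\GL_n$}, Amer. J. Math. \textbf{140} (2018), 1399--1422.

\bibitem{jpss79} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, \emph{Automorphic forms on $\GL(3)$, I and II}, Ann. of Math. \textbf{109} (1979), 169--258.

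\bibitem{jpss81} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, \emph{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris S\'er. I \textbf{292} (1981), 567--571.

\bibitem{jpss} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983), 367--464.

\bibitem{js} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations, I and II}, Amer. J. Math. \textbf{103} (1981), 499--558 and 777--815.

\bibitem{jns} D.~Jiang, C.~Nien and S.~Stevens, \emph{Towards the Jacquet conjecture on the local converse problem for $p$-adic $\GL_n$}, J. Eur. Math. Soc. \textbf{17} (2015), 991--1007.

\bibitem{ls} D.~C.~Luo and S.~Stevens, \emph{The local Langlands correspondence for middle supercuspidal representations of $p$-adic $\GL(2n)$}, arXiv:2608.20225.

\bibitem{mw} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.

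\bibitem{ps} V.~Pa\v sk\=unas and S.~Stevens, \emph{On the realization of maximal simple types and epsilon factors of pairs}, Amer. J. Math. \textbf{130} (2008), 1211--1261; arXiv:math/0603051.

\bibitem{shahidi} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981), 297--355.

\end{thebibliography}

\end{document}
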